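\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\e}{\mathbf e}
\allowdisplaybreaks

\begin{document}

\title[Non-uniqueness with only horizontal viscosity]{Non-uniqueness for the 3D Navier--Stokes equations with only horizontal viscosity: H\"older continuous initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Non-uniqueness; anisotropic Navier--Stokes equations; horizontal eddy viscosity; Leray--Hopf solutions.}
\subjclass[2020]{35A02, 35Q30, 76D03, 76E05, 86A05.}

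\begin{abstract}
We study the unforced incompressible Navier--Stokes equations on $\T^3$ with viscosity only in the horizontal directions. Solutions with more than half a vertical derivative are known to be unique. We prove that the exponent $\frac12$ cannot be lowered. For every $s<\frac12$, there is an arbitrarily small initial velocity in $C^s\cap H^s$, with any prescribed number of horizontal derivatives, that gives rise to a continuum of global Leray--Hopf solutions. These solutions remain in $C^s\cap H^s$ and satisfy the energy equality. The proof uses anisotropic parabolic estimates to exhibit and control a long-wave instability of thin tilted shear layers.
\end{abstract}

\maketitle

\section{Introduction}

In models of the ocean and the atmosphere, molecular viscosity is replaced by eddy viscosity, whose vertical coefficient is smaller than the horizontal one by several orders of magnitude; see Pedlosky \cite{Ped}. Dropping the vertical coefficient leads to the anisotropic Navier--Stokes equations
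\begin{equation}\label{NS}
\partial_tu+(u\cdot\nabla)u+\nabla p-\Delta_Hu=0,\qquad\nabla\cdot u=0,\qquad u|_{t=0}=u_0.
\end{equation}
Here $u=(u^1,u^2,u^3)$ is the velocity, $p$ is the pressure, $\nabla_H=(\partial_x,\partial_y)$, and $\Delta_H=\partial_x^2+\partial_y^2$. We work on $\T^3=(\mathbb R/2\pi\mathbb Z)^3$. The viscosity has been normalized to one by scaling.

The theory of \eqref{NS} is set in the spaces $H^{0,s}$ of $L^2$ functions with $s$ vertical derivatives in $L^2$. Chemin--Desjardins--Gallagher--Grenier \cite{CDGG} proved local existence, and global existence for small data, when $s>\frac12$. They obtained uniqueness for $s>\frac32$. Iftimie \cite{If} closed this gap by showing that, for $s>\frac12$, there is at most one solution with
\begin{equation}\label{class}
u\in L^\infty(0,T;H^{0,s}),\qquad\nabla_Hu\in L^2(0,T;H^{0,s}).
\end{equation}
Paicu treated the periodic case in \cite{Pa2}, and reached the critical Besov space with half a vertical derivative in \cite{Pa1}. Later results, such as those of Chemin--Zhang \cite{CZ} and Liu--Paicu--Zhang \cite{LPZ}, enlarge the class of data but keep this half derivative. Recently, Feng--Wang--Wu \cite{FWW} proved norm inflation in $H^{1/2}$. Norm inflation does not decide whether a given datum can have two solutions. To our knowledge, it has remained open whether uniqueness survives below the exponent $\frac12$, even for small H\"older continuous data.

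For the Navier--Stokes equations with full viscosity, Jia--\v Sver\'ak \cite{JS} proposed to derive non-uniqueness of Leray--Hopf solutions from linear instability. Albritton--Bru\'e--Colombo \cite{ABC} did so with a force, building on Vishik \cite{Vi}. Unforced examples have been announced by Hou--Wang--Yang \cite{HWY} and Hou--Qin--Song--Zhang \cite{HQSZ}. Coiculescu--Palasek \cite{CP} obtained two smooth solutions from a critical datum of infinite energy. With full viscosity, such data have to be unbounded, because of weak--strong uniqueness.

The hydrostatic counterpart of \eqref{NS}, the system of primitive equations with horizontal viscosity, is globally well-posed for regular data by the work of Cao--Li--Titi \cite{CLT}. Cao--Li--Titi--Wang \cite{CLTW} lowered the regularity required in the case of vertical diffusivity by means of anisotropic parabolic estimates. In this paper, we turn to the uniqueness question for \eqref{NS}, and answer that question negatively.

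We write $\xi=(k,\ell,\mu)\in\mathbb Z^3$ for the frequency dual to $(x,y,z)$, $\hat f(\xi)$ for Fourier coefficients, and $\mathbb P$ for the Leray projection. We set $\Q(f,g)=-\mathbb P\nabla\cdot(f\otimes g)$.

\begin{definition}
A divergence-free field $u\in C_w([0,\infty);L^2)$ with $\nabla_Hu\in L^2(0,\infty;L^2)$ is a global Leray--Hopf solution of \eqref{NS} if $u(0)=u_0$, the equation $\partial_tu-\Delta_Hu=\Q(u,u)$ holds in distributions, and
\begin{equation}\label{energy}
\|u(t)\|_{L^2}^2+2\int_0^t\|\nabla_Hu\|_{L^2}^2\,dr\le\|u_0\|_{L^2}^2\qquad\text{for all }t\ge0.
\end{equation}
\end{definition}

For every $U_0=U_0(y,z)$ in $L^2$, the parallel flow $\bar u=(e^{t\partial_y^2}U_0,0,0)$ is such a solution.

\begin{theorem}\label{main}
Let $s\in(0,\frac12)$, $\delta>0$, and let $m\ge1$ be an integer. There is a function $U_0=U_0(y,z)$ with
\[
\sum_{j=0}^m\big(\|\partial_y^jU_0\|_{C^s}+\|\partial_y^jU_0\|_{H^s}\big)\le\delta
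\]
such that \eqref{NS}, with $u_0=(U_0,0,0)$, has a family of global Leray--Hopf solutions $u_h$, $h\in[0,2\pi)$, in addition to the parallel flow $\bar u$. They have the following properties:

(i) $u_h-\bar u\in C([0,\infty);H^3)$, and both $u_h$ and $\nabla_Hu_h$ belong to $C([0,\infty);C^s\cap H^s)$;

(ii) equality holds in \eqref{energy} for all $t\ge0$;

(iii) no two of the solutions $\bar u$, $u_h$ coincide on any interval $[0,T]$ with $T>0$.
\end{theorem}

\begin{remark}
The solutions in Theorem \ref{main} belong to the class \eqref{class}. Hence uniqueness in that class fails on $\T^3$ for every $s<\frac12$, and the exponent in \cite{If,Pa2} is sharp. Neither smallness, horizontal regularity of the datum, nor the energy equality restores uniqueness. The theorem does not address the endpoint $H^{0,1/2}$, the whole space, or the two-dimensional problem.
\end{remark}

The mechanism is an instability of the layer $U=ae^{-K^2t}\sin(Ky+Mz)$, where $M\gg K$. It involves a loop resembling a device of \cite{CLTW}: freeze the vertical variable, solve the momentum equation as a horizontal heat equation with the vertical advection as a source, and only then integrate in $z$ to recover the vertical velocity. In \cite{CLTW} this loop is estimated, whereas here the leading part of the analogous loop is computed exactly. A slowly varying vertical velocity $v^3$ produces, on each level, a horizontal velocity with $(\partial_t-\Delta_H)v^1\approx-v^3\partial_zU$. The stress $Uv^1$, averaged over the fast vertical oscillation, then drives $v^3$. For a wave vector $\xi$ with $\ell\mu<0$, the resulting growth rate is about
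\[
\Big(\frac{2|\ell\mu|}{|\xi|^2}\,k^2a^2MK\Big)^{1/3}.
\]
The amplitude enters only through $aM^{1/2}$, the size of the layer in $H^{0,1/2}$. Thus a layer can be tiny in $C^s$ and still amplify a fixed long wave by a large factor before it decays. We superpose infinitely many layers, which act in turn on time intervals accumulating at $t=0$. Their total amplification is infinite, so the wave can emerge from zero.

There are three difficulties in making this rigorous. First, the growth rate results from a cancellation between two sidebands, which the other interactions must not destroy. We introduce a norm in which all those interactions are small. Second, the nonlinearity excites harmonics in $x$ that grow faster than the wave itself. Since the rate $|k|^{2/3}$ is sublinear, an exponential weight in $k$ controls them. Third, such weights do not tolerate the loss of a vertical derivative in the nonlinearity. We therefore use them only for a Galerkin approximation, whose errors are small enough to be removed by a crude $H^3$ estimate.

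Several ingredients have known antecedents. Sideband analysis of a sinusoidal flow goes back to Meshalkin--Sinai \cite{MS}. The passage from instability to non-uniqueness follows the strategy of \cite{JS,Vi,ABC}, and lacunary data acting from infinite frequency downwards appear in \cite{CP}. Combining a very accurate approximation with a crude energy estimate is the method of Grenier \cite{Gr}. The weight $e^{\sqrt t|\ell|}$ used below is of Foias--Temam type \cite{FT}.

Section \ref{sec2} contains three preliminary lemmas. In Section \ref{sec3} we define the parallel flow and estimate, in order, the linearized system, the unstable mode, and the Galerkin approximation. Theorem \ref{main} is proved in Section \ref{sec4}.

\section{Preliminaries}\label{sec2}

\begin{lemma}\label{H3}
Let $u_0\in H^3$ be divergence free with zero mean.

(i) System \eqref{NS} has a maximal solution $u\in C([0,T^*);H^3)$. It is unique among solutions bounded in $H^3$, it satisfies the energy equality, and its $H^3$ norm is unbounded if $T^*<\infty$.

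(ii) If $\tilde u$ is smooth and divergence free, and $\partial_t\tilde u-\Delta_H\tilde u-\Q(\tilde u,\tilde u)=f$, then $\zeta=u-\tilde u$ satisfies
\[
\frac d{dt}\|\zeta\|_{H^3}\le C\big(\|\tilde u\|_{W^{4,\infty}}+\|\zeta\|_{H^3}\big)\|\zeta\|_{H^3}+\|f\|_{H^3}.
\]

(iii) There is an absolute constant $c_0>0$ such that $T^*=\infty$ if $\|u_0\|_{H^3}\le c_0$.
\end{lemma}

\begin{proof}
Parts (i) and (ii) are the classical energy theory for the Euler equations \cite[Chapter 3]{MB}, to which $\Delta_H$ only adds a term of good sign. For (iii), that theory gives
\[
\frac12\frac d{dt}\|u\|_{H^3}^2+\|\nabla_Hu\|_{H^3}^2=-\mathcal T(u,u,u),\qquad
\mathcal T(f,g,h)=\sum_{|\alpha|\le3}\int[\partial^\alpha,f\cdot\nabla]g\cdot\partial^\alpha h,
\]
and $\mathcal T$ is bounded on $(H^3)^3$. Write $u=u^\flat+u^\sharp$, where $u^\flat$ is the horizontal average. The third component of $u^\flat$ vanishes, so $\mathcal T(u^\flat,u^\flat,u^\flat)=0$. The terms with exactly one argument $u^\sharp$ vanish upon horizontal integration. Therefore
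\[
|\mathcal T(u,u,u)|\le C\|u\|_{H^3}\|u^\sharp\|_{H^3}^2\le C\|u\|_{H^3}\|\nabla_Hu\|_{H^3}^2,
\]
and a small $H^3$ norm cannot increase.
\end{proof}

The next two lemmas bound solutions of Volterra equations from above and from below.

\begin{lemma}\label{upper}
Let $\sigma(t)=\sigma_0e^{-\beta t}$ with $\sigma_0,\beta>0$, and let $Y$ solve
\[
Y(t)=1+\int_\tau^t\sigma(t')\int_\tau^{t'}(t'-r)\sigma(r)^2Y(r)\,dr\,dt',\qquad t\ge\tau.
\]
Then $Y(t)\le\big(1+\sigma(\tau)(t-\tau)\big)\exp\int_\tau^t\sigma$.
\end{lemma}

\begin{proof}
Put $Z(t)=\int_\tau^t(t-r)\sigma(r)^2Y(r)\,dr$ and $X=Z'/\sigma$. The functions $X,Y,Z$ are nonnegative, and
\[
Y'=\sigma Z,\qquad Z'=\sigma X,\qquad X'=\sigma Y+\beta X.
\]
Hence $X+Y+Z\le e^{\beta(t-\tau)}\exp\int_\tau^t\sigma$. It follows that $Y'(t)\le\sigma(\tau)\exp\int_\tau^t\sigma$, and we integrate.
\end{proof}

\begin{lemma}\label{lower}
Let $\lambda\ge2$, and let $W\ge0$ be a continuous function with
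\[
W(t)\ge1+\lambda^3\int_0^te^{-2t'}\int_0^{t'}(t'-r)W(r)\,dr\,dt'.
\]
Then $W(t)\ge c\lambda^{-3/2}e^{3\lambda/2}$ for $t\ge2\lambda$, where $c>0$ is absolute.
\end{lemma}

\begin{proof}
Let $j=\lfloor\lambda/2\rfloor$. Write $t'-r$ as an integral over $(r,t')$ and iterate $j$ times to get
\[
W(t)\ge\lambda^{3j}\int_{t>r_1>\dots>r_{3j}>0}\ \prod_{i=1}^je^{-2r_{3i-2}}\,dr_1\cdots dr_{3j}.
\]
In the variables $h_p=r_p-r_{p+1}$, with $r_{3j+1}=0$, the integrand is $\prod_pe^{-2\lceil p/3\rceil h_p}$. Its integral over all $h_p>0$ equals $8^{-j}(j!)^{-3}$. Under the corresponding probability measure, $r_1=\sum_ph_p$ has mean at most $3j/2\le t/2$. By Markov's inequality, the constraint $r_1<t$ removes at most half of the mass. Thus $W(t)\ge\frac12(j^j/j!)^3$, and the bound $j!\le e\sqrt j\,(j/e)^j$ completes the proof.
\end{proof}

\section{A priori estimates}\label{sec3}

Fix $s,m,\delta$ as in Theorem \ref{main}. Choose integers $N,b,\kappa,L\geq1$ with
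\[
N\ge12,\qquad N\big(\tfrac12-s\big)\ge m+4,\qquad b=1200N,\qquad\kappa=1000bN,\qquad L^2\ge300\kappa.
\]
The last parameter is an integer $K_0$, which is always taken large enough in terms of these and of $\delta$. Constants $C$ may depend on $s,m,N,b,\kappa,L$, but not on $K_0$ or on any running index. For $n\ge0$, set
\begin{gather*}
K_n=K_0^{b^n},\qquad M_n=K_n^N,\qquad R_n=M_n^7,\qquad t_n=K_n^{-1.99},\\
g_n=\kappa\log K_n,\qquad a_n=\big(g_n^3K_n^5/M_n\big)^{1/2},\qquad\eta_n=(0,K_n,M_n).
\end{gather*}
Then
\begin{equation}\label{par}
K_{n+1}^2t_{n+1}=K_{n+1}^{0.01}=M_n^{12},\qquad a_nK_n\le1,\qquad a_nK_n^mM_n^s\le K_n^{-1}.
\end{equation}
The parallel flow is
\begin{equation}\label{flow}
\bar u=(U,0,0),\qquad U=\sum_{n\ge1}A_n(t)\sin(K_ny+M_nz),\qquad A_n(t)=a_ne^{-K_n^2t}.
\end{equation}
We denote by $\bar u_{\le n}$ and $U_{\le n}$ the sums over the first $n$ layers.

The $n$th layer acts on the interval $I_n=[t_{n+1},t_n]$. To measure the amplification that is still to come, define a continuous decreasing function $F$ on $(0,t_1]$ by
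\[
F(t_1)=g_0,\qquad-F'(t)=g_nK_n^2e^{-\frac23K_n^2t}+t_n^{-1}\quad\text{on }I_n,\quad n\ge1.
\]
Since $K_n^2t_{n+1}$ is small and $K_n^2t_n$ is large, $D_n:=F(t_{n+1})-F(t_n)$ satisfies
\begin{equation}\label{Dn}
g_n\le D_n\le\tfrac32g_ne^{-\frac23K_n^2t_{n+1}}+1\le2g_n.
\end{equation}
In particular, $F(t_n)\ge g_{n-1}=1000N\log K_n$, so that
\begin{equation}\label{Fbig}
e^{-F(t)}\le R_n^{-120}\qquad\text{on }I_n.
\end{equation}

Next we introduce the weight. Let $\rho(\xi)$ be the least number of terms needed to write $(0,\ell,\mu)$ as a sum of vectors taken from $\pm(0,1,0)$, $\pm(0,0,1)$, and $\pm\eta_i$, $i\ge1$. Set
\[
\Phi(t,\xi)=\rho(\xi)+\sqrt t\,|\ell|,\qquad\|v\|_t=\sum_\xi e^{\Phi(t,\xi)}|\hat v(\xi)|.
\]
The function $\Phi(t,\cdot)$ is even and subadditive. For $\tau\le t$, Young's inequality gives
\begin{equation}\label{weight}
e^{\Phi(t,\eta_i)}A_i(t)\le Ca_i,\qquad\Phi(t,\xi)-\Phi(\tau,\xi)\le1+\tfrac14\ell^2(t-\tau).
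\end{equation}

\begin{proposition}\label{tails}
For $n\ge0$ and $t\ge t_{n+1}$,
\[
\|\bar u-\bar u_{\le n}\|_{W^{4,\infty}}\le e^{-M_n^5},\qquad\text{and}\qquad|k|+\Phi(t,\xi)\ge M_n^5\quad\text{if }|\xi|>R_n.
\]
\end{proposition}

\begin{proof}
By \eqref{par}, the norm is at most $C\sum_{i>n}M_i^4\exp(-M_{i-1}^{12})$, and $M_i=M_{i-1}^b$. This gives the first bound.

For the second, suppose that $|k|+\Phi(t,\xi)<M_n^5$, and take a shortest representation of $(0,\ell,\mu)$. If it uses no $\eta_i$ with $i>n$, then $|\xi|\le2M_n^6\le R_n$. Otherwise, let $i>n$ be the largest index used. Then $|\ell|\ge K_i-M_n^5K_{i-1}\ge K_{n+1}/2$. By \eqref{par}, $\sqrt t\,|\ell|\ge M_n^6/2$, which contradicts our assumption.
\end{proof}

Let $\Pi_n$ be the Fourier projection onto $|\xi|\le R_n$. Let $X_n$ be the space of complex, divergence-free, mean-zero fields in the range of $\Pi_n$, and $X_{n,k}$ its subspace with $x$-frequency $k$. On $I_n$ we approximate the equation for $u-\bar u$ by the finite-dimensional system
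\begin{equation}\label{gal}
\partial_tv-\Delta_Hv=\mathcal B_nv+\Pi_n\Q(v,v),\qquad\mathcal B_nv=\Pi_n\big(\Q(\bar u_{\le n},v)+\Q(v,\bar u_{\le n})\big).
\end{equation}
Denote by $S_n(t,\tau)$ the solution operator of $\partial_tv-\Delta_Hv=\mathcal B_nv$. It preserves each $X_{n,k}$, because $\bar u$ does not depend on $x$.

In the rest of this section, $n\ge1$, and we omit the subscript $n$ from $K,M,R,a,g,\eta,A$.

\subsection{Reduction of the linearized system}

Write $v_\perp=(v^2,v^3)$, $\nabla_\perp=(\partial_y,\partial_z)$, and $q=(\ell,\mu)$. Solving for the pressure gives
\begin{equation}\label{perp}
(\mathcal B_nv)_\perp=\Pi_n\Big(-U_{\le n}\partial_xv_\perp+2\nabla_\perp\Delta^{-1}\partial_x(v_\perp\cdot\nabla_\perp U_{\le n})\Big).
\end{equation}
Let $k\ne0$. A field in $X_{n,k}$ is determined by $v_\perp$, and we identify the two. For an amplitude $V=(V^2,V^3)$ at the frequency $\xi$, define
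\[
|V|_\xi=|V^2|+|\xi|^{1/2}|V^3|,\qquad\|v\|_{t,*}=\sum_\xi e^{\Phi(t,\xi)}|\hat v_\perp(\xi)|_\xi.
\]
Since $k\hat v^1=-q\cdot\hat v_\perp$, we have
\begin{equation}\label{equiv}
\|v\|_t\le2R\|v\|_{t,*},\qquad\|v\|_{t,*}\le2R^{1/2}\|v\|_t\qquad\text{on }X_{n,k}.
\end{equation}
By \eqref{perp}, the $i$th layer sends the amplitude $V$ at $\xi$ to the amplitude
\begin{equation}\label{step}
\frac{kA_i(t)}2\Big(\mp V+\frac{2q'}{|\xi'|^2}(K_iV^2+M_iV^3)\Big)\qquad\text{at }\xi'=(k,q')=\xi\pm\eta_i.
\end{equation}

Call $\xi$ \emph{low} if $|\xi|\le K^6$. As $\xi$ ranges over the low frequencies, the triples $\{\xi,\xi+\eta,\xi-\eta\}$ are disjoint and lie in the ball of radius $R$. We isolate the main interactions within each triple. For low $\xi$, let
\begin{align*}
&B^\uparrow\text{ send }V\text{ at }\xi\text{ to }\pm\tfrac12kA(t)\,(0,V^3)\text{ at }\xi\pm\eta,\\
&B^\downarrow\text{ send }V\text{ at }\xi\pm\eta\text{ to }kA(t)M|\xi|^{-2}V^3q\text{ at }\xi.
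\end{align*}
Both operators vanish on all other frequencies. Set $E=\mathcal B_n-B^\uparrow-B^\downarrow$.

\begin{proposition}\label{reduce}
For $k\ne0$, $v\in X_{n,k}$, and $t\in I_n$,
\[
\|B^\uparrow v\|_{t,*}+\|B^\downarrow v\|_{t,*}\le Cg^{3/2}K^{5/2}|k|\,\|v\|_{t,*},\qquad\|Ev\|_{t,*}\le K^{0.01}|k|\,\|v\|_{t,*}.
\]
\end{proposition}

\begin{proof}
By \eqref{weight} and subadditivity, we may ignore $\Phi$ if we replace $A_i(t)$ by $Ca_i$. The first bound follows from $M/2\le|\xi\pm\eta|\le2M$ for low $\xi$, together with $aM^{1/2}=g^{3/2}K^{5/2}$.

In \eqref{step}, we have
\[
|q'|_{\xi'}\le2|\xi'|^{3/2},\qquad|\xi'|\le|\xi|+2M_i,\qquad\max\{|\xi|,|\xi'|\}\ge M_i/2.
\]
Hence the map \eqref{step} has norm at most
\[
C|k|a_i\Big(K_i+\big(M_i/\min\{|\xi|,|\xi'|\}\big)^{1/2}\Big).
\]
The layers $i<n$ therefore contribute at most $C|k|K_{n-1}^3$ in total. For $i=n$, if neither $\xi$ nor $\xi'$ is low, the bound is $C|k|a(K+M^{1/2}K^{-3})\le C|k|$.

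If $i=n$ and $\xi$ is low, then $2Mq'/|\xi'|^2=\pm(0,2)+O(K^6/M)$. The difference between \eqref{step} and $B^\uparrow$ then has norm at most $C|k|a(K+K^6M^{-1/2})\le C|k|$.

If $i=n$ and $\xi'$ is low, then $B^\downarrow$ is exactly the term containing $MV^3$. The other two terms have norm at most $C|k|aK\le C|k|$, because $|\xi'|\le|\xi|$.

Summing these contributions and using $CK_{n-1}^3\le K^{0.01}$ proves the second bound.
\end{proof}

Let $S_n^0(t,\tau)$ be the solution operator of the reduced system
\[
\partial_tv-\Delta_Hv=(B^\uparrow+B^\downarrow)v.
\]
Suppose that at time $\tau$ only one low frequency $\xi$ is present. Let $V(t)$ be the amplitude at $\xi$, let $Y_\pm(t)$ be the third components at $\xi\pm\eta$, and put $d=k^2+\ell^2$. Then
\[
Y_\pm'+(d+K^2\pm2K\ell)Y_\pm=\pm\tfrac12kAV^3,\qquad V'+dV=kAM|\xi|^{-2}(Y_++Y_-)\,q.
\]
We solve the two horizontal heat equations for $Y_\pm$ and add the results. Using $A(r)e^{-K^2(t-r)}=A(t)$ and $a^2M=g^3K^5$, we obtain the closed equation
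\begin{equation}\label{volt}
V'+dV=-k^2g^3K^5e^{-2K^2t}\frac q{|\xi|^2}\int_\tau^te^{-d(t-r)}\sinh\big(2K\ell(t-r)\big)V^3(r)\,dr.
\end{equation}

\subsection{Anisotropic parabolic estimates}

Set $\gamma_0=0$, $\gamma_{\pm1}=1$, and $\gamma_k=0.9|k|$ for $|k|\ge2$.

\begin{proposition}\label{linear}
Let $t_{n+1}\le\tau\le t\le t_n$, $D=F(\tau)-F(t)$, and $v\in X_{n,k}$. Then
\begin{equation}\label{lin1}
\|S_n(t,\tau)v\|_t\le R^2e^{\gamma_kD}\|v\|_\tau\qquad\text{for all }k,
\end{equation}
and
\begin{equation}\label{lin2}
\|S_n(t,\tau)v\|_{t,*}\le2K^{1.07}e^{\gamma_kD}\|v\|_{\tau,*}\qquad\text{for }k\ne0.
\end{equation}
If $k=1$ and $v$ has only low frequencies, then
\begin{equation}\label{lin3}
\|(S_n-S_n^0)(t,\tau)v\|_{t,*}\le2K^{-0.36}e^D\|v\|_{\tau,*}.
\end{equation}
\end{proposition}

\begin{proof}
All operator norms below are taken between the norms at the initial and final times. By \eqref{weight}, $e^{(t-\tau)\Delta_H}$ has norm at most $e$. The definition of $F$ gives
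\begin{equation}\label{time}
t-\tau\le K^{-1.99}D,\qquad\int_\tau^tgK^2e^{-\frac23K^2r}\,dr\le D.
\end{equation}

If $k=0$, then $v_\perp$ solves the horizontal heat equation, and $v^1$ solves it with the source $-\Pi_n(v_\perp\cdot\nabla_\perp U_{\le n})$. By \eqref{weight}, $S_n$ has norm at most $CM$, which gives \eqref{lin1}. From now on $k\ne0$.

\emph{The low modes.} Let $V$ solve \eqref{volt}. Put
\[
\widetilde V(t)=e^{\ell^2(t-\tau)/4}V(t),\qquad\sigma(t)=|k|^{2/3}gK^2e^{-\frac23K^2t}.
\]
We use the inequalities
\[
|\sinh\theta|\le|\theta|e^{|\theta|},\qquad2K|\ell|\le\tfrac34\ell^2+\tfrac43K^2,\qquad2|\ell\mu|\le|\xi|^2.
\]
They show that the kernel in the equation for $\widetilde V^3$ is bounded by
\[
k^2g^3K^6e^{-2K^2t}e^{\frac43K^2(t-r)}(t-r)=\sigma(t)\sigma(r)^2(t-r).
\]
The kernel in the equation for $\widetilde V^2$ is bounded by twice this quantity. The remaining damping $d-\ell^2/4$ is nonnegative. Comparison with the function $Y$ of Lemma \ref{upper} therefore gives
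\[
|\widetilde V^3(t)|\le Y(t)|V^3(\tau)|,\qquad|\widetilde V^2(t)|\le|V^2(\tau)|+2Y(t)|V^3(\tau)|.
\]
Let $G(t,\tau)$ be the block of $S_n^0(t,\tau)$ that maps low modes to low modes. By Lemma \ref{upper}, \eqref{weight}, and \eqref{time},
\begin{equation}\label{G}
\|G(t,\tau)\|\le C\big(1+K^{0.02}|k|D\big)e^{|k|^{2/3}D}.
\end{equation}

\emph{The reduced system.} Split a solution of the reduced system into its low part $v^{\rm lo}$ and the rest $v^{\rm hi}$. Duhamel's formula gives
\begin{align*}
v^{\rm lo}(t)&=G(t,\tau)v^{\rm lo}(\tau)+\int_\tau^tG(t,r)B^\downarrow(r)e^{(r-\tau)\Delta_H}v^{\rm hi}(\tau)\,dr,\\
v^{\rm hi}(t)&=e^{(t-\tau)\Delta_H}v^{\rm hi}(\tau)+\int_\tau^te^{(t-r)\Delta_H}B^\uparrow(r)v^{\rm lo}(r)\,dr.
\end{align*}
By Proposition \ref{reduce} and \eqref{time}, each time integral costs a factor of at most $K^{0.52}|k|D$. With \eqref{G}, this yields
\[
\|S_n^0(t,\tau)\|\le CK^{1.06}(1+|k|D)^3e^{|k|^{2/3}D}.
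\]
If $v^{\rm hi}(\tau)=0$, only one integral occurs, and $K^{1.06}$ can be replaced by $K^{0.54}$.

For $|k|=1$, we use $D\le2g$. For $|k|\ge2$, we use $|k|^{2/3}\le0.8|k|$ and $(1+|k|D)^3\le Ce^{0.05|k|D}$. Thus
\begin{equation}\label{S0}
\|S_n^0(t,\tau)\|\le K^{1.07}e^D\quad(|k|=1),\qquad\|S_n^0(t,\tau)\|\le K^{1.07}e^{0.85|k|D}\quad(|k|\ge2).
\end{equation}
For $|k|=1$ and low data, the bound improves to $K^{0.55}e^D$.

\emph{The full system.} We apply Gr\"onwall's inequality to
\[
S_n(t,\tau)=S_n^0(t,\tau)+\int_\tau^tS_n^0(t,r)E(r)S_n(r,\tau)\,dr.
\]
By Proposition \ref{reduce}, $S_n$ obeys \eqref{S0} with the additional factor
\[
\exp\big(K^{1.08}|k|(t-\tau)\big)\le\exp\big(K^{-0.91}|k|D\big).
\]
This factor is at most $2$ if $|k|=1$, and at most $e^{0.05|k|D}$ in general. This proves \eqref{lin2}, and \eqref{lin1} follows from \eqref{equiv}.

Finally, $S_n-S_n^0=\int_\tau^tS_n(t,r)E(r)S_n^0(r,\tau)\,dr$. For $k=1$ and low data, its norm is at most $2K^{1.07+0.01+0.55}t_ne^D=2K^{-0.36}e^D$, which is \eqref{lin3}.
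\end{proof}

\subsection{Growth of the unstable mode}

The wave to be amplified is
\[
\xi_0=(1,L,-L),\qquad\e=(2L,-1,1)\,e^{i(x+Ly-Lz)}.
\]
It is divergence free, it is low for every $n$, and $\|\e\|_{t,*}\le C$ for $t\le1$.

\begin{proposition}\label{growth}
There is a number $\Lambda_n\ge K^{-0.01}e^{D_n}$ such that
\[
\Pi_{n-1}S_n^0(t_n,t_{n+1})\e=\Lambda_n\e.
\]
\end{proposition}

\begin{proof}
For $\xi=\xi_0$, equation \eqref{volt} preserves the direction $(-1,1)$, and the kernel in the equation for $V^3$ is nonnegative. The projection $\Pi_{n-1}$ keeps $\xi_0$ and removes $\xi_0\pm\eta$. Hence the identity holds with $\Lambda_n=V^3(t_n)$, where $V^3(t_{n+1})=1$.

Since $\sinh\theta\ge\theta$ for $\theta\ge0$, the function $e^{(1+L^2)(t-t_{n+1})}V^3(t)$ satisfies the hypothesis of Lemma \ref{lower} in the variable $K^2(t-t_{n+1})$, with
\[
\lambda^3=\frac{2L^2}{1+2L^2}\,g^3e^{-2K^2t_{n+1}}.
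\]
Here $2\le\lambda\le g$ and $K^2(t_n-t_{n+1})\ge2g$, so the lemma applies at $t=t_n$. By \eqref{Dn} and the choice of $L$,
\[
\tfrac32\lambda\ge(1-L^{-2})\tfrac32ge^{-\frac23K^2t_{n+1}}\ge D_n-1-\frac{3g}{2L^2}\ge D_n-1-0.005\log K.
\]
Therefore $\Lambda_n\ge C^{-1}g^{-3/2}K^{-0.005}e^{D_n}\ge K^{-0.01}e^{D_n}$.
\end{proof}

Define $\theta_0=e^{-F(t_1)}=K_0^{-\kappa}$ and $\theta_n=\theta_{n-1}/\Lambda_n$. Then
\begin{equation}\label{theta}
\theta_n\le(K_1\cdots K_n)^{0.01}e^{-F(t_{n+1})}\le K_n^{0.02}e^{-F(t_{n+1})}.
\end{equation}
Fix $J\ge1$. For $n=J,J-1,\dots,1$, define $\phi_n$ on $I_n$ by
\[
\phi_J(t_{J+1})=\theta_J\e,\qquad\phi_n(t)=S_n(t,t_{n+1})\phi_n(t_{n+1}),\qquad\phi_{n-1}(t_n)=\Pi_{n-1}\phi_n(t_n).
\]

\begin{proposition}\label{signal}
For $1\le n\le J$ and $t\in I_n$,
\[
2\|\phi_n(t)\|_t\le R^2e^{-F(t)}.
\]
Moreover, $|\hat\phi_1^3(\xi_0,t_1)|\ge\theta_0/2$.
\end{proposition}

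\begin{proof}
We claim that
\begin{equation}\label{ind}
\|\phi_n(t_{n+1})-\theta_n\e\|_{t_{n+1},*}\le K_{n+1}^{-1/4}\theta_n,\qquad0\le n\le J.
\end{equation}
This is clear for $n=J$. Suppose that it holds for some $n\ge1$. By \eqref{lin2}, \eqref{lin3}, and Proposition \ref{growth},
\begin{align*}
\|\phi_{n-1}(t_n)-\theta_{n-1}\e\|_{t_n,*}&\le\theta_ne^{D_n}\big(CK^{-0.36}+2K^{1.07}K_{n+1}^{-1/4}\big)\\
&\le\theta_{n-1}K^{0.01}\big(CK^{-0.36}+2K^{1.07-b/4}\big)\le K^{-1/4}\theta_{n-1}.
\end{align*}
This proves \eqref{ind}. Its case $n=0$ gives the lower bound. By \eqref{lin2}, \eqref{theta}, and \eqref{ind}, we have $\|\phi_n(t)\|_{t,*}\le CK^{1.09}e^{-F(t)}$. The upper bound now follows from \eqref{equiv}.
\end{proof}

\subsection{A priori estimate on the Galerkin approximation}

For $n=J,\dots,1$, let $v_n$ be the real solution of \eqref{gal} on $I_n$ with
\[
v_J(t_{J+1})=2\theta_J\operatorname{Re}\e,\qquad v_n(t_{n+1})=\Pi_nv_{n+1}(t_{n+1})\quad(n<J).
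\]

\begin{proposition}\label{nonlinear}
Each $v_n$ exists on the whole of $I_n$ and satisfies
\begin{equation}\label{vn}
\sum_\xi e^{|k|+\Phi(t,\xi)}|\hat v_n(\xi,t)|\le R_n^{-100}.
\end{equation}
Moreover, $|\hat v_1^3(\xi_0,t_1)|\ge\theta_0/4$.
\end{proposition}

\begin{proof}
Put $\psi_n=v_n-2\operatorname{Re}\phi_n$, so that $\psi_J(t_{J+1})=0$. Define
\[
\Gamma_k=0.9\max\{|k|,2\},\qquad[\psi]_t=\sum_\xi e^{\Gamma_kF(t)+\Phi(t,\xi)}|\hat\psi(\xi)|,\qquad\varepsilon_n=e^{-F(t_n)/10}.
\]
The sequence $\varepsilon_n$ decreases, and $\varepsilon_n\le R_n^{-12}$ by \eqref{Fbig}. Since $\gamma_k\le\Gamma_k$, estimate \eqref{lin1} gives
\begin{equation}\label{brk}
[S_n(t,\tau)\psi]_t\le R_n^2[\psi]_\tau\qquad\text{for }\psi\in X_n.
\end{equation}

We show by continuity that $[\psi_n(t)]_t\le\varepsilon_n$ on $I_n$. Let $t\in I_n$, and suppose that $[\psi_j(r)]_r\le\varepsilon_j$ whenever $r\le t$ and $r\in I_j$. The field $2\operatorname{Re}\phi_j$ has only the $x$-frequencies $\pm1$, and
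\[
\Gamma_0=\Gamma_{\pm2}=1.8,\qquad\Gamma_{k\pm1}\le\Gamma_k+0.9,\qquad\Gamma_{k+k'}\le\Gamma_k+\Gamma_{k'}.
\]
The derivative in $\Pi_j\Q$ costs at most $R_j$. By Proposition \ref{signal} and the subadditivity of $\Phi$,
\[
[\Pi_j\Q(v_j,v_j)]_r\le R_j\Big(R_j^4e^{-0.2F(r)}+2R_j^2e^{-0.1F(r)}\varepsilon_j+\varepsilon_j^2\Big)\le4R_j^5\varepsilon_j^2.
\]
We now apply Duhamel's formula across the intervals $I_J,\dots,I_n$. The projections do not increase $[\,\cdot\,]_t$. By \eqref{brk}, a source acting on $I_j$ is amplified by at most $\prod_{i\le j}R_i^2\le R_j^4$. Hence
\[
[\psi_n(t)]_t\le\sum_{j=n}^J4R_j^9\varepsilon_j^2\le\varepsilon_n\sum_{j\ge n}4R_j^{-3}\le\frac{\varepsilon_n}2.
\]
This closes the continuity argument. It also gives existence on $I_n$, as \eqref{gal} is finite dimensional.

Since $F\ge3$, we have $\Gamma_kF\ge|k|+F$. The left side of \eqref{vn} is therefore at most $(eR_n^2+1)e^{-F(t)}$, and \eqref{Fbig} gives \eqref{vn}. Finally,
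\[
|\hat v_1^3(\xi_0,t_1)|\ge\tfrac12\theta_0-e^{-1.8F(t_1)}\ge\tfrac14\theta_0.\qedhere
\]
\end{proof}

\subsection{Overall a priori estimates}

\begin{corollary}\label{overall}
For $1\le n\le J$, the field $\tilde u_n=\bar u+v_n$ solves
\[
\partial_t\tilde u_n-\Delta_H\tilde u_n-\Q(\tilde u_n,\tilde u_n)=f_n\qquad\text{on }I_n,
\]
and on this interval
\[
\|v_n\|_{W^{4,\infty}}\le R_n^{-90},\qquad\|\tilde u_n\|_{W^{4,\infty}}\le CM_n^4,\qquad\|f_n\|_{H^3}\le e^{-M_n^5}.
\]
For $n<J$, we also have $\|(\tilde u_{n+1}-\tilde u_n)(t_{n+1})\|_{H^3}\le e^{-M_n^5}$.
\end{corollary}

\begin{proof}
The first two bounds follow from \eqref{vn}, \eqref{flow}, and Proposition \ref{tails}. By \eqref{gal},
\begin{align*}
f_n={}&-(1-\Pi_n)\big(\Q(\bar u_{\le n},v_n)+\Q(v_n,\bar u_{\le n})+\Q(v_n,v_n)\big)\\
&-\Q(\bar u-\bar u_{\le n},v_n)-\Q(v_n,\bar u-\bar u_{\le n}).
\end{align*}
The first line involves only frequencies with $R_n<|\xi|\le2R_n$. At these frequencies, $|k|+\Phi\ge M_n^5$ by Proposition \ref{tails}. The weight $|k|+\Phi$ is subadditive, and $\|\bar u_{\le n}\|_t\le C$ by \eqref{weight}. Thus \eqref{vn} bounds the $H^3$ norm of the first line by $CR_n^{-96}e^{-M_n^5}$. The second line is bounded by $CR_n^{-90}e^{-M_n^5}$, again by Proposition \ref{tails}.

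The jump at $t_{n+1}$ equals $(1-\Pi_n)v_{n+1}(t_{n+1})$. By Proposition \ref{tails} and \eqref{vn}, its $H^3$ norm is at most $CR_{n+1}^{-97}e^{-M_n^5}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec4}

\noindent\textbf{The initial datum.} Let $U_0=U|_{t=0}$, with $U$ given by \eqref{flow}. By \eqref{par}, the norm of $U_0$ in the theorem is at most $C\sum_{n\ge1}K_n^{-1}\le\delta$. The series for $\bar u$ and $\nabla_H\bar u$ converge in $C^s\cap H^s$ uniformly in $t\ge0$, so both fields are continuous in time with values in this space. For $t>0$, $\bar u$ is smooth.

\medskip
\noindent\textbf{Exact solutions starting at positive times.} Fix $J\ge1$. Let $u^J$ be the solution given by Lemma \ref{H3} with $u^J(t_{J+1})=\tilde u_J(t_{J+1})$, and set $\zeta=u^J-\tilde u_n$ on $I_n$. As long as $\|\zeta\|_{H^3}\le1$, Lemma \ref{H3}(ii) and Corollary \ref{overall} give
\[
\frac d{dt}\|\zeta\|_{H^3}\le CM_n^4\|\zeta\|_{H^3}+e^{-M_n^5}\qquad\text{on }I_n.
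\]
The function $\zeta$ vanishes at $t_{J+1}$. For $n<J$, it jumps by at most $e^{-M_n^5}$ in $H^3$ at $t_{n+1}$. Since $Ct_n\le1$, Gr\"onwall's inequality yields
\[
\|\zeta(t)\|_{H^3}\le\sum_{j=n}^J2e^{-M_j^5}\exp\Big(\sum_{i\le j}M_i^4\Big)\le e^{-M_n^4},\qquad t\in I_n.
\]
By continuity and Lemma \ref{H3}(i), $u^J$ exists on $[t_{J+1},t_1]$ and this bound holds throughout. Note that $e^{-M_1^4}$ is much smaller than $\theta_0=K_0^{-\kappa}$. Using Proposition \ref{nonlinear} and $\bar u^3=0$, we conclude that
\begin{equation}\label{unif}
\|u^J(t)-\bar u(t)\|_{H^3}\le R_n^{-1}\quad(t\in I_n,\ n\le J),\qquad\big|\widehat{(u^J)^3}(\xi_0,t_1)\big|\ge\frac{\theta_0}8.
\end{equation}
These bounds do not depend on $J$.

\medskip
\noindent\textbf{Global existence of a second solution.} On each interval $[t_{n+1},t_1]$, the fields $u^J$, $J\ge n$, are bounded in $H^3$, and their time derivatives are bounded in $H^1$. By the Arzel\`a--Ascoli theorem and a diagonal argument, a subsequence converges in $C([t_{n+1},t_1];H^2)$ for every $n$. The limit $u$ solves the equations on $(0,t_1]$, has zero mean, and satisfies \eqref{unif}.

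By Lemma \ref{H3}(i), $u\in C((0,t_1];H^3)$. By \eqref{unif}, $u(t)-\bar u(t)\to0$ in $H^3$ as $t\to0$. Proposition \ref{tails} with $n=0$ gives
\[
\|u(t_1)\|_{H^3}\le R_1^{-1}+Ce^{-M_0^5}\le c_0.
\]
Lemma \ref{H3}(iii) therefore extends $u$ to all positive times. Thus $u-\bar u\in C([0,\infty);H^3)$ and $u(0)=u_0$. Since $H^2\subset C^s\cap H^s$, property (i) holds for $u$.

The energy equality holds between any two positive times, by Lemma \ref{H3}(i). As $u$ is continuous in $L^2$ at $t=0$, it also holds between $0$ and any $t>0$. Hence $u$ is a global Leray--Hopf solution with property (ii).

\medskip
\noindent\textbf{Non-uniqueness.} For $h\in[0,2\pi)$, set $u_h(x,y,z,t)=u(x+h,y,z,t)$. Since $\bar u$ does not depend on $x$, each $u_h$ is a global Leray--Hopf solution with datum $u_0$ that satisfies (i) and (ii). By \eqref{unif},
\[
\widehat{u_h^3}(\xi_0,t_1)=e^{ih}\,\widehat{u^3}(\xi_0,t_1)\ne0,
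\]
while the same coefficient of $\bar u$ is zero. So these solutions are pairwise different at time $t_1$. If two of them coincided on some interval $[0,T]$ with $T>0$, uniqueness in $H^3$ from time $T$ would make them coincide for all times. This proves (iii) and completes the proof. \qed

\end{document}
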